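# Holonomic $\mathcal D$-modules, weak Lefschetz theorems in higher degree, and the topology of subvarieties with ample normal bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weak Lefschetz theorem of Nori, Napier and Ramachandran is given a counterpart in every degree below the dimension of the subvariety. Let $Y$ be a $d$-dimensional subvariety with ample normal bundle, of any codimension, in a smooth projective variety $X$. We prove that one constructible complex on $X$ computes the cohomology of a tubular neighborhood of $Y$ in degrees less than $d$, over every Zariski open subset of $X$ and with coefficients in every local system on that subset. The reason is that, in these degrees, the coherent cohomology of the formal neighborhood of $Y$ comes from a regular holonomic complex of $\mathcal D_X$-modules. This extends Hartshorne's theorem on formal functions to higher cohomology, and Ogus' theorem from $\mathbb P^n$ to arbitrary $X$. In particular, the coherent cohomological dimension of $X\setminus Y$ equals its cohomological dimension for perverse sheaves.

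## 0. Introduction

In [NR], Napier and Ramachandran extended Nori's weak Lefschetz theorem [No] to subvarieties of arbitrary codimension. Their result applies in the following situation, which we fix for the whole paper.

> $X$ is a connected smooth complex projective variety of dimension $n$, and $\Phi:U\to X$ is a local biholomorphism from a complex manifold $U$. The connected compact analytic subspace $Y\subset U$ is locally a complete intersection of dimension $d$, with $0<d<n$, and its normal bundle $N$ is ample.

We put $f=\Phi|_Y$ and $c=n-d$. Embeddings and immersions with ample normal bundle are the main examples.

**Theorem (Napier–Ramachandran).** *If $V$ is a connected neighborhood of $Y$ and $Z\subset X$ is a nonempty Zariski open set, then the image of $\pi_1(V\cap\Phi^{-1}(Z))$ in $\pi_1(Z)$ has finite index, bounded independently of $V$ and $Z$.*

This is a statement in degree zero: the homotopy fiber of $V\cap\Phi^{-1}(Z)\to Z$ has finitely many components. The same is true of its algebraic precursor, which says that the formal rational functions along $Y$ form a finite extension of $\mathbb C(X)$ (Hartshorne [H1]; see also [HM]). For an ample divisor, on the other hand, the Lefschetz hyperplane theorem controls all degrees less than $d$.

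The classical results in higher degree require more than an ample normal bundle. Those of Barth [Ba] and Ogus [Og] concern $X=\mathbb P^n$. Ogus showed that there the cohomology of the formal neighborhood of $Y$ in degrees less than $d$ is determined by the topology of $Y$. Other homogeneous spaces are studied in [Fa] and [Ko]. The Lefschetz theorem of Ottem [Ot] allows any $X$, but its hypothesis includes that $X\setminus Y$ has the least possible cohomological dimension. From the ampleness of $N$ alone, one knows that each of the formal cohomology groups in degree less than $d$ is finite dimensional ([H1]; see [Ha] for partially ample $N$).

We show here that an ample normal bundle suffices for a Lefschetz theorem in the whole range. Some terminology is needed. Let $Z\subset X$ be a nonempty Zariski open set, and triangulate $U$ so that $Y$ and $\Phi^{-1}(X\setminus Z)$ are subcomplexes. For small open regular neighborhoods $V$ of $Y$, the homotopy type of the connected manifold
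$$W_Z=V\cap\Phi^{-1}(Z)$$
does not depend on $V$. Local systems are complex and, except in Sect. 3, of finite rank. A map of graded vector spaces is a *$d$-isomorphism* if it is bijective in degrees less than $d$ and injective in degree $d$.

**Theorem 0.1.** *There are a bounded constructible complex $\mathcal P$ on $X$, with no cohomology in negative degrees, and a morphism $\epsilon:\Phi^{-1}\mathcal P\to\mathbb C$ defined near $Y$, with the following properties.*

(i) *For every nonempty Zariski open set $Z\subset X$ and every local system $\Lambda$ on $Z$, the map*
$$H^*(Z,\mathcal P\otimes\Lambda)\longrightarrow H^*(W_Z,\Phi^{-1}\Lambda)$$
*induced by $\epsilon$ is a $d$-isomorphism.*

(ii) *On a dense Zariski open set $Z_0$, the cohomology sheaves of $\mathcal P$ are local systems $\mathbb L^q$, and $\mathbb L^q=0$ unless $0\le q<d$.*

*Remarks.* 1. Over $Z_0$, and in degrees less than $d$, the neighborhood of $Y$ therefore has the cohomology of a fiber bundle whose fiber has the finite Betti numbers $r_q=\operatorname{rank}\mathbb L^q$. The number $r_0$ is the index in the theorem of Napier and Ramachandran. For an ample divisor, $\mathcal P=\mathbb C_X$.

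2. The range of degrees is optimal. When $2d\le n$, the Gauss–Manin local systems of any smooth projective family over $X$, in degrees less than $d$, occur as the $\mathbb L^q$. Both facts are proved in Sect. 1, where (i) is also extended to all perverse sheaves.

**Corollary 0.2.** *Let $Z\subset Z_0$ be a nonempty Zariski open set.*

(a) *Suppose that the universal covering $\widetilde Z$ is contractible, so that $F=W_Z\times_Z\widetilde Z$ is the homotopy fiber of $W_Z\to Z$. For $i<d$, the classes in $H^i(F,\mathbb C)$ pulled back from the spaces $W_Z\times_ZZ''$, where $Z''$ runs over all finite coverings of $Z$, span a space of dimension at most $r_i$.*

(b) *Suppose that $d\geq2$, and let $Z'\to Z$ be the finite covering attached to the image of $\pi_1(W_Z)$. Then $H^1(Z',\Lambda)\to H^1(W_Z,\Lambda)$ is bijective for all irreducible local systems $\Lambda$ on $Z$, with at most $r_1$ exceptions. For every connected finite covering $Z''\to Z'$,*
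$$b_1(Z'')\le b_1(W_Z\times_{Z'}Z'')\le b_1(Z'')+r_1 .$$

By Artin's theorem on good neighborhoods, the sets $Z$ allowed in (a) form a basis for the Zariski topology of $Z_0$.

Theorem 0.1 comes from a statement about the formal completion $\widehat U$ of $U$ along $Y$.

**Theorem 0.3.** *There is a complex $P$ of algebraic $\mathcal D_X$-modules, whose cohomology is regular holonomic and lies in degrees $0,\dots,d-1$, together with $d$-isomorphisms*
$$H^*(X,P\otimes E)\longrightarrow H^*(\widehat U,\widehat{\Phi^*E})$$
*natural in the vector bundle $E$ on $X$. In particular, for $i<d$ the limit*
$$\varinjlim_A H^i(\widehat U,\widehat{\Phi^*\mathcal O(A)})$$
*over the effective divisors $A$ on $X$ has finite dimension $r_i$ over $\mathbb C(X)$ and carries a flat connection with regular singularities.*

The proof has two steps. First, differential operators on $X$ act on the groups $H^i(\widehat U,\widehat{\Phi^*L^m})$, where $L$ is ample, and for $i<d$ these groups have dimension $O(m^n)$. In degree zero, Hartshorne combined this estimate with the multiplication of functions. In higher degree we combine it with Bernstein's criterion [Be] and obtain holonomicity. Second, $P$ is characterized by a universal property that is unchanged when the exponential factors of all holonomic modules are doubled. So $P$ has no nonzero exponential factors, and the Riemann–Hilbert correspondence turns it into $\mathcal P$. The use of differential operators in local cohomology goes back to Ogus [Og] and Lyubeznik [Ly].

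A further consequence is a converse to Artin's vanishing theorem. For a variety $T$, let $\operatorname{cd}T$ be the largest $i$ such that $H^i(T,\mathcal F)\neq0$ for some algebraic coherent sheaf $\mathcal F$. Let $\operatorname{pcd}T$ be the largest $i$ such that $H^i(T,\mathcal G)\ne0$ for some algebraically constructible perverse sheaf $\mathcal G$ of complex vector spaces.

**Theorem 0.4.** *If $U=X$ and $\Phi$ is the identity, then $\operatorname{cd}(X\setminus Y)=\operatorname{pcd}(X\setminus Y)$.*

*Remark.* We do not know whether the entire space $H^i(F,\mathbb C)$ in Corollary 0.2(a) is finite dimensional for $0<i<d$. Nor does the method give information about integral coefficients.

Theorems 0.1 and 0.3 and Corollary 0.2 are proved in Sect. 1, using a regularity criterion established in Sect. 2. In Sect. 3 the $L^2$ $\bar\partial$-method is used to admit local systems of Hilbert spaces when $Z=X$. In degree zero this recovers the finite index theorem of [NR] for $\pi_1(Y)\to\pi_1(X)$. Theorem 0.4 is proved in Sect. 4, which does not depend on Sect. 3.

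## 1. Weak Lefschetz theorems in higher degree

Write $\mathcal O=\mathcal O_X$ and $\mathcal D=\mathcal D_X$. In this section $\mathcal D$-modules are algebraic quasi-coherent left modules. Their tensor products are taken over $\mathcal O$, and both tensor products and morphisms are understood in the derived category. Since $X$ is projective, algebraic and analytic holonomic complexes form equivalent categories. This follows from GAGA and the existence of global good filtrations [Ma]. We denote either category by $D^b_{\rm hol}(X)$.

For $M\in D^b_{\rm hol}(X)$, put $\operatorname{Sol}M=R\mathcal Hom_{\mathcal D}(M,\mathcal O)$, computed analytically. We use the following standard facts ([Ka], [Me], [HTT]).

* The complex $\operatorname{Sol}M$ is constructible, and $R\mathcal Hom(\operatorname{Sol}M,\mathbb C_X)=R\mathcal Hom_{\mathcal D}(\mathcal O,M)$.
* The cohomology of $M$ lies in degrees $[a,b]$ if and only if the perverse cohomology of $\operatorname{Sol}M[n]$ lies in degrees $[-b,-a]$.
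* On regular holonomic complexes, $\operatorname{Sol}$ is an anti-equivalence onto the constructible derived category, and it commutes with tensor products.
* For a closed analytic subset $A$, the algebraic local cohomology $R\Gamma_{[A]}\mathcal O$ is regular holonomic, with solution complex $\mathbb C_A$.

Let $Y_k\subset U$ be defined by $\mathcal I_Y^{k+1}$, and set
$$\mathcal T_k=\Phi_*\mathcal Ext^c_{\mathcal O_U}(\mathcal O_{Y_k},\mathcal O_U),\qquad \mathcal T=\varinjlim\mathcal T_k,\qquad \mathcal N=\mathcal T[-c].$$
Each $Y_k$ is Cohen–Macaulay of codimension $c$. It is finite over $X$, hence projective. The coherent sheaves $\mathcal T_k$ form an increasing filtration of $\mathcal T$, with
$$\mathcal T_k/\mathcal T_{k-1}=f_*(\operatorname{Sym}^kN\otimes\det N).$$
Locally on $X$, the complex $\mathcal N=\Phi_*R\Gamma_{[Y]}\mathcal O_U$ is a finite direct sum of algebraic local cohomology complexes. It is therefore regular holonomic, and
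$$\operatorname{Sol}\mathcal N=f_*\mathbb C_Y .$$

Ampleness enters only through the next estimate, whose proof is given at the end of the section.

**Lemma 1.1.** *If $L$ is an ample line bundle on $X$ and $j>0$, then $\dim H^j(X,\mathcal T\otimes K_X\otimes L^{-m})=O(m^n)$ for $m\geq 1$. Moreover, $H^j(X,\mathcal T\otimes E)$ is finite dimensional for every vector bundle $E$.*

We first realize the cohomology of $\widehat U$ on $X$.

**Lemma 1.2.** *There are a bounded below complex $B$ of $\mathcal D$-modules and a morphism $\eta:B\otimes\mathcal N\to\mathcal O$ such that $\alpha\mapsto\eta\circ(\alpha\otimes1)$ is a bijection*
$$\operatorname{Hom}_{\mathcal D}(M,B[i])\cong\operatorname{Hom}_{\mathcal D}(M\otimes\mathcal N,\mathcal O[i])\tag{1}$$
*for every bounded complex $M$ and every $i$. For each vector bundle $E$ on $X$ there are natural isomorphisms*
$$H^i(X,B\otimes E)\cong\operatorname{Ext}^i_{\mathcal O}(\mathcal N,E)\cong H^{d-i}(X,\mathcal T\otimes K_X\otimes E^*)^*\cong H^i(\widehat U,\widehat{\Phi^*E}),\tag{2}$$
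*the first of which is induced by $\eta$.*

*Proof.* Represent $\mathcal N$ by a bounded complex $\mathcal N^\bullet$ of $\mathcal O$-flat $\mathcal D$-modules, and let $J^\bullet$ be an injective resolution of the $\mathcal D$-module $\mathcal O$. The functor $M\mapsto M\otimes\mathcal N^p$ on the Grothendieck category of $\mathcal D$-modules is exact and preserves direct sums. It thus has a right adjoint $R_p$, which preserves injectives. Let $B$ be the total complex with $R_p(J^q)$ in degree $q-p$, and let $\eta$ be the counit. Then
$$\operatorname{Hom}^\bullet(M,B)=\operatorname{Hom}^\bullet(M\otimes\mathcal N^\bullet,J^\bullet),$$
which proves (1).

Take $M=\mathcal D\otimes E^*$ in (1). The usual isomorphism of left modules
$$(\mathcal D\otimes E^*)\otimes\mathcal N\cong\mathcal D\otimes(E^*\otimes\mathcal N),$$
in which the right side is an induced module, gives the first isomorphism in (2). The second is Serre duality on $X$.

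Since $K_U=\Phi^*K_X$, duality on $Y_k$ identifies $H^i(Y_k,\Phi^*E)$ with the dual of $H^{d-i}(X,\mathcal T_k\otimes K_X\otimes E^*)$. These spaces are finite dimensional, so their inverse limit is $H^i(\widehat U,\widehat{\Phi^*E})$. This gives the third isomorphism. ∎

**Proposition 1.3.** *The $\mathcal D$-module $\mathcal H^i(B)$ is zero for $i<0$ and holonomic for $i<d$.*

*Proof.* We can cover $X$ by affine open sets $X_0=X\setminus H$, where $H$ is an effective ample divisor and $X_0$ admits an étale map $x=(x_1,\dots,x_n):X_0\to\mathbb A^n$. Fix one of them, and let $\partial_1,\dots,\partial_n$ be the corresponding vector fields. We have
$$\Gamma:=\Gamma(X_0,\mathcal H^i(B))=H^i(X_0,B)=\varinjlim_mH^i(X,B(mH)).$$
By (2), this vanishes for $i<0$. Suppose that $0\le i<d$. The $x_j$ and $\partial_j$ make $\Gamma$ a module over the Weyl algebra $A_n$.

Choose $e\geq1$ so that each $x_j$ is a global section of $\mathcal O(eH)$ and each $\partial_j$ is a global section of $T_X((e-1)H)$. For any $\mathcal D$-module $M$, the rule $u\otimes h\mapsto\nabla u\otimes h+u\otimes dh$ defines a $\mathbb C$-linear map
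$$M(mH)\longrightarrow\Omega^1_X\otimes M((m+1)H)$$
that is natural in $M$. Contracting with $\partial_j$, we obtain a map of complexes $B(mH)\to B((m+e)H)$ which restricts to the action of $\partial_j$ on $X_0$. Multiplication by $x_j$ gives a map between the same complexes.

Let $\Gamma_k\subset\Gamma$ be the image of $H^i(X,B(ekH))$. These subspaces increase and exhaust $\Gamma$. By the preceding paragraph, (2), and Lemma 1.1,
$$x_j\Gamma_k+\partial_j\Gamma_k\subset\Gamma_{k+1},\qquad\dim\Gamma_k=O(k^n).$$
Bernstein's criterion ([Be]; see [Co, Ch. 10, §3]) states that an $A_n$-module with such a filtration is finitely generated and holonomic.

The inverse image $\mathcal O(X_0)\otimes_{\mathbb C[x]}\Gamma$ is then a holonomic $\mathcal D(X_0)$-module. Multiplication maps it $\mathcal D(X_0)$-linearly onto $\Gamma$. Hence $\mathcal H^i(B)$ is holonomic on $X_0$. ∎

Put
$$P=\tau_{<d}B\in D^b_{\rm hol}(X),$$
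and continue to write $\eta$ for the induced morphism $P\otimes\mathcal N\to\mathcal O$.

**Theorem 1.4.** *The complex $P$ is regular holonomic. For every bounded complex $M$ of $\mathcal D$-modules with cohomology in degrees $\le0$, the morphism $\eta$ induces a $d$-isomorphism*
$$\operatorname{Ext}^*_{\mathcal D}(M,P)\longrightarrow\operatorname{Ext}^*_{\mathcal D}(M\otimes\mathcal N,\mathcal O).$$

*Proof.* We have $\operatorname{Ext}^i_{\mathcal D}(M,\tau_{\ge d}B)=0$ for $i<d$. The second assertion follows from (1) and the triangle $P\to B\to\tau_{\geq d}B$.

In particular, $P$ represents the functor
$$h(M)=\operatorname{Hom}_{\mathcal D}(M\otimes\mathcal N,\mathcal O)$$
on the category of holonomic complexes with cohomology in degrees less than $d$. Theorem 2.1 below provides an autoequivalence $\sigma$ of $D^b_{\rm hol}(X)$ that preserves this category. Because $\mathcal N$ is regular, part (a) of that theorem gives natural isomorphisms
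$$h(\sigma M)\cong\operatorname{Hom}_{\mathcal D}(\sigma(M\otimes\mathcal N),\sigma\mathcal O)\cong h(M).$$
By Yoneda's lemma, $\sigma P\cong P$. Part (b) of Theorem 2.1 shows that $P$ is regular. ∎

Define
$$\mathcal K=\operatorname{Sol}P,\qquad\mathcal P=R\mathcal Hom(\mathcal K,\mathbb C_X)=R\mathcal Hom_{\mathcal D}(\mathcal O,P).$$
Let $Z_0$ be a dense Zariski open set on which all the $\mathcal H^q(P)$ are vector bundles with connection. There $\mathcal H^q(\mathcal P)$ is the local system $\mathbb L^q$ of flat sections of $\mathcal H^q(P)$. Also, $\mathcal P$ has no cohomology in negative degrees.

*Proof of Theorem 0.3.* The map $H^*(X,P\otimes E)\to H^*(X,B\otimes E)$ is a $d$-isomorphism. Now apply (2) and Theorem 1.4. By (2), the direct limit in the statement is the stalk of $\mathcal H^i(B)$ at the generic point of $X$. ∎

The topological form of Theorem 1.4 is the following.

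**Theorem 1.5.** *There is a class $\epsilon\in H^0(Y,f^{-1}\mathcal K)$ such that, for every constructible complex $\mathcal G$ on $X$ with $\mathcal G[n]\in{}^pD^{\ge0}$, the map*
$$\operatorname{Ext}^*(\mathcal K,\mathcal G)\longrightarrow H^*(Y,f^{-1}\mathcal G),\qquad\alpha\mapsto\alpha(\epsilon),$$
*is a $d$-isomorphism. This property and the condition $\mathcal K[n]\in{}^pD^{\geq1-d}$ determine $(\mathcal K,\epsilon)$ up to unique isomorphism.*

*Proof.* For regular holonomic $M$ there is a natural isomorphism
$$\operatorname{Ext}^i_{\mathcal D}(M\otimes\mathcal N,\mathcal O)\cong H^i(X,\operatorname{Sol}M\otimes f_*\mathbb C_Y)=H^i(Y,f^{-1}\operatorname{Sol}M).$$
Let $\epsilon$ be the class corresponding to $\eta$ when $M=P$. Write $\mathcal G=\operatorname{Sol}M$, with $M$ regular holonomic and in degrees $\le0$. Since $P$ is regular, $\operatorname{Ext}^i_{\mathcal D}(M,P)=\operatorname{Ext}^i(\mathcal K,\mathcal G)$. Theorem 1.4 now gives the first assertion.

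The case of degree $d-1$ says that $(\mathcal K,\epsilon)$ corepresents $\mathcal G\mapsto H^0(Y,f^{-1}\mathcal G)$ on the complexes with $\mathcal G[n]\in{}^pD^{\geq1-d}$. This proves uniqueness. ∎

*Proof of Theorem 0.1.* Part (ii) was observed above. The class $\epsilon$ extends to $H^0(V,\Phi^{-1}\mathcal K)$ for some neighborhood $V$ of $Y$. By biduality it is then a morphism $\Phi^{-1}\mathcal P\to\mathbb C$ on $V$.

Let $j:Z\to X$ be the inclusion, and take $\mathcal G=Rj_*\Lambda$. Then $\mathcal G[n]\in{}^pD^{\geq0}$, and
$$\operatorname{Ext}^i(\mathcal K,\mathcal G)=H^i(Z,\mathcal P\otimes\Lambda).$$
Since $\Phi$ is locally biholomorphic and $Y$ is compact,
$$H^i(Y,f^{-1}\mathcal G)=\varinjlim_VH^i(V\cap\Phi^{-1}(Z),\Phi^{-1}\Lambda)=H^i(W_Z,\Phi^{-1}\Lambda).$$
So (i) follows from Theorem 1.5. ∎

*Proof of Corollary 0.2.* (a) Since $\widetilde Z$ is contractible, $H^i(\widetilde Z,\mathcal P)$ has dimension $r_i$. Let $A\subset H^i(F,\mathbb C)$ be its image under $\epsilon$. A local system $\Lambda$ on $Z$ becomes constant on $\widetilde Z$, with fiber $\Lambda_0$ say. Every class in $H^i(W_Z,\Lambda)$ comes from $H^i(Z,\mathcal P\otimes\Lambda)$, so its pullback to $F$ lies in $A\otimes\Lambda_0$. Apply this to the direct image of $\mathbb C_{Z''}$.

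(b) Let $p:Z'\to Z$ be the covering. It is finite by [NR]. The lift $W_Z\to Z'$ gives a map $\Phi^{-1}p_*\mathbb C\to\mathbb C$, and $\epsilon$ gives a map $\Phi^{-1}\mathbb L^0\to\mathbb C$. For every $\Lambda$, these induce isomorphisms
$$H^0(Z,p_*\mathbb C\otimes\Lambda)\cong H^0(W_Z,\Lambda)\cong H^0(Z,\mathbb L^0\otimes\Lambda).$$
By Yoneda's lemma, $\mathbb L^0\cong p_*\mathbb C$ compatibly with the two maps. In particular, $r_0=\deg p$.

As $d\geq2$, Theorem 0.1 and the hypercohomology spectral sequence give an exact sequence
$$0\to H^1(Z',\Lambda)\to H^1(W_Z,\Lambda)\to H^0(Z,\mathbb L^1\otimes\Lambda).$$
For irreducible $\Lambda$, the last term vanishes unless $\Lambda^*$ embeds in $\mathbb L^1$. This leaves at most $r_1$ exceptions.

For $q:Z''\to Z'$, take $\Lambda=p_*q_*\mathbb C$. The last term becomes $H^0(Z'',\mathbb L^1)$, which has dimension at most $r_1$. Since $q_*\mathbb C$ is a direct summand of $p^{-1}\Lambda$, the inequalities follow. ∎

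*Remarks.* 1. Let $g:\mathcal X\to X$ be a smooth morphism of connected projective manifolds. Let $Y\subset\mathcal X$ be a smooth $d$-dimensional complete intersection of ample divisors such that $f=g|_Y$ is an immersion. The normal bundle of $f$ is a quotient of $N_{Y/\mathcal X}$, so it is ample. If $2d\le n$, a general complete intersection of high degree is immersed, because the $d$-planes meeting $\ker dg$ have codimension $n-d+1>d$ in the Grassmannian.

In this situation
$$\mathcal P=\tau_{<d}Rg_*\mathbb C,\qquad\text{so}\qquad\mathbb L^q=R^qg_*\mathbb C\quad(q<d).$$
Indeed, let $\mathcal G[n]\in{}^pD^{\ge0}$, and consider
$$H^*(X,\tau_{<d}Rg_*\mathbb C\otimes\mathcal G)\to H^*(\mathcal X,g^{-1}\mathcal G)\to H^*(Y,f^{-1}\mathcal G).$$
The first map is a $d$-isomorphism because $\mathcal G$ has no cohomology in negative degrees. The second is one by Artin vanishing, since $\mathcal X\setminus Y$ is a union of $\dim\mathcal X-d$ affine open sets. The uniqueness in Theorem 1.5 gives the formula.

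2. Bijectivity cannot be achieved in degree $d$, even for a line $Y\subset\mathbb P^2$. Let $\mathcal P'$ be any constructible complex in nonnegative degrees, locally constant on a dense Zariski open set $Z_1$. Let $Z$ be the complement in $Z_1$ of a general curve of degree $m$. The Gysin sequence bounds $\dim H^1(Z,\mathcal P')$ independently of $m$, whereas $b_1(W_Z)\ge m-1$.

It remains to prove the estimate.

*Proof of Lemma 1.1.* Let $S=\mathbb P(N)$, a projective scheme of dimension $n-1$, and let $\xi=\mathcal O_S(1)$, which is ample. Let $A$ be the pullback of $\det N\otimes f^*K_X$ to $S$, and write $L$ also for the pullback of $L$. The filtration $\{\mathcal T_k\}$ gives
$$\dim H^j(X,\mathcal T\otimes K_X\otimes L^{-m})\le\sum_{k\geq0}h^j(S,\xi^k\otimes A\otimes L^{-m}).$$
The analogous sum for $\mathcal T\otimes E$ is finite by Serre vanishing. This proves the second assertion.

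Choose $a\geq1$ so that $\xi^a\otimes L^{-1}$ is ample. By Fujita's vanishing theorem [La, Theorem 1.4.35], there is a $k_0$, independent of $m$, such that the terms with $k\ge k_0+am$ vanish. Every remaining $k$ has the form $al+r$ with $0\le l\le m$ and $0\le r\le k_0+a$. Put
$$G=(\xi^a\otimes L^{-1})\oplus L^{-1},\qquad A'=\bigoplus_{r=0}^{k_0+a}\xi^r\otimes A .$$
The sum is then at most
$$h^j(S,\operatorname{Sym}^mG\otimes A')=h^j(\mathbb P(G),\mathcal O(m)\otimes A').$$
This is $O(m^n)$ because $\mathbb P(G)$ has dimension $n$ [La, Example 1.2.33]. ∎

## 2. Results from the irregular Riemann–Hilbert correspondence

We now construct the autoequivalence used in Theorem 1.4. Multiplying the exponential factors of a connection by a positive number, while keeping its Stokes data, is a known operation; see Mochizuki [Mo]. We need it as a functor on the derived category.

For a complex manifold $X$, D'Agnolo and Kashiwara [DK1] define the category $\mathrm E^b(X)$ of enhanced ind-sheaves. It is a quotient of a derived category of ind-sheaves on the bordered space $X\times\mathbb R_\infty$. Let $t$ be the real coordinate and $\pi$ the projection to $X$. The basic objects are
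$$\mathbb C^{\mathrm E}=\text{“}\varinjlim_{a\to\infty}\text{”}\,\mathbb C_{\{t\ge a\}},\qquad\mathbb E^{\varphi}=\text{“}\varinjlim_{a\to\infty}\text{”}\,\mathbb C_{\{t+\operatorname{Re}\varphi\geq a\}},$$
where $\varphi$ is a holomorphic function on an open subset. We use three facts about the enhanced solution functor $\operatorname{Sol}^{\mathrm E}:D^b_{\rm hol}(X)^{\rm op}\to\mathrm E^b(X)$.

**(E1)** ([DK1, §9]; see also [I, §2].) The functor $\operatorname{Sol}^{\mathrm E}$ is fully faithful and commutes with inverse images, and $\operatorname{Sol}^{\mathrm E}\mathcal O=\mathbb C^{\mathrm E}$. For regular holonomic $R$ there is an isomorphism, natural in $M$,
$$\operatorname{Sol}^{\mathrm E}(M\otimes R)\cong\operatorname{Sol}^{\mathrm E}M\otimes\pi^{-1}\operatorname{Sol}R .$$
The ordinary solution complex is recovered as
$$\operatorname{Sol}M\cong R\mathcal Hom^{\mathrm E}(\mathbb C_{\{t\geq0\}}\oplus\mathbb C_{\{t\le0\}},\operatorname{Sol}^{\mathrm E}M).$$

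**(E2)** (Ito [I, Theorem 1.1].) The essential image of $\operatorname{Sol}^{\mathrm E}$ consists of the complexes whose cohomology objects are $\mathbb C$-constructible. This means that, for some complex stratification, they acquire a normal form on each stratum after modifications and local ramified coverings of its closure. An object in normal form is locally a sum of copies of $\mathbb C^{\mathrm E}$ on the stratum. On small sectors along the boundary it is a finite sum of objects $\mathbb E^\varphi$, with the $\varphi$ in a good set of meromorphic functions.

**(E3)** ([DK2].) Let $M$ be a holonomic module on a curve. On a small sector at a point, $\operatorname{Sol}^{\mathrm E}M$ is the direct sum of the $\mathbb E^\varphi$, where $\varphi$ runs with multiplicity over the exponential factors of $M$. Conversely, $\operatorname{Sol}^{\mathrm E}M$ determines these factors modulo bounded functions.

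**Theorem 2.1.** *Let $X$ be a smooth projective variety. There is a triangulated autoequivalence $\sigma$ of $D^b_{\rm hol}(X)$, preserving the standard $t$-structure, with the following properties.*

(a) *$\sigma\mathcal O\cong\mathcal O$, and for each regular holonomic $R$ there is an isomorphism $\sigma(M\otimes R)\cong\sigma M\otimes R$ natural in $M$.*

(b) *If $\sigma M\cong M$, then $M$ is regular.*

*Proof.* The automorphism $(x,t)\mapsto(x,2t)$ induces an autoequivalence $\mu$ of $\mathrm E^b(X)$. It commutes with taking cohomology objects, with inverse images, and with the functors $\otimes\,\pi^{-1}\mathcal G$. It fixes $\mathbb C^{\mathrm E}$, $\mathbb C_{\{t\geq0\}}$ and $\mathbb C_{\{t\le0\}}$, and it sends $\mathbb E^\varphi$ to $\mathbb E^{2\varphi}$.

Goodness of a set of meromorphic functions is unaffected when the set is multiplied by a nonzero constant. So by (E2), both $\mu$ and $\mu^{-1}$ preserve the essential image of $\operatorname{Sol}^{\mathrm E}$. We define $\sigma$ by
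$$\operatorname{Sol}^{\mathrm E}\circ\,\sigma\cong\mu\circ\operatorname{Sol}^{\mathrm E}.$$
Now (E1) gives (a) and shows that $\sigma$ commutes with inverse images. It also gives $\operatorname{Sol}\sigma M\cong\operatorname{Sol}M$. Since $\operatorname{Sol}M$ determines the range of degrees in which $M$ has cohomology, $\sigma$ preserves the $t$-structure.

Suppose that $\sigma M\cong M$. Let $\gamma:C\to X$ be a morphism from a smooth projective curve, and let $M'$ be a cohomology module of $L\gamma^*M$. Then $\sigma M'\cong M'$. By (E3), the polar parts of the exponential factors of $M'$ on any small sector form a finite set that is stable under multiplication by $2$. They are therefore zero, so $M'$ is regular. The curve criterion for regularity [HTT, Theorem 6.1.6] now shows that $M$ is regular. ∎

## 3. A further generalization of the weak Lefschetz theorem

Local systems of finite rank may fail to detect that a subgroup has infinite index. Napier and Ramachandran avoid this difficulty by working with $L^2$ sections on coverings. Their method can be combined with Sect. 1 in all degrees.

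**Theorem 3.1.** *Let $\Lambda$ be the local system on $X$ defined by a representation of $\pi_1(X)$ by bounded operators on a separable Hilbert space $\mathfrak h$. Then $\epsilon$ induces a $d$-isomorphism*
$$H^*(X,\mathcal P\otimes\Lambda)\longrightarrow H^*(Y,f^{-1}\Lambda).$$

In this section sheaves are analytic. A *Hilbert bundle* is a locally trivial holomorphic bundle of separable Hilbert spaces, and we identify it with its sheaf of sections. The trivial bundle with fiber $\mathfrak h$ is denoted by $\mathcal O^{\mathfrak h}$.

**Lemma 3.2.** *Every Hilbert bundle $\mathcal E$ on $X$ fits into a locally split exact sequence of Hilbert bundles*
$$0\to\mathcal E\to E\otimes\mathcal O^{\mathfrak h'}\to\mathcal E'\to0,$$
*where $E$ is a line bundle.*

*Proof.* We argue as in [NR, Sect. 2]. Give $\mathcal E^*$ a smooth Hermitian metric. Its curvature is bounded, since $X$ is compact. Let $L$ be a positive line bundle, with curvature form $\omega$.

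For $x\in X$, choose coordinates $z$ centered at $x$ and a cutoff function $\chi$ equal to $1$ near $x$, and put $\varphi=n\chi\log|z|^2$. Using a finite atlas, we may assume that $i\partial\bar\partial\varphi$ is bounded below independently of $x$. So for some $m$ independent of $x$, the bundle $\mathcal E^*\otimes L^m\otimes K_X^{-1}$ with the weight $e^{-\varphi}$ has curvature at least $\omega$ in the sense of Nakano.

Extend a given vector in the fiber of $\mathcal E^*\otimes L^m$ at $x$ to a local holomorphic section $u$. The Hörmander–Skoda–Demailly estimate holds for Hilbert bundles [Le, Sect. 5]. It gives a solution of $\bar\partial w=\bar\partial(\chi u)$ with $\int|w|^2e^{-\varphi}<\infty$. Then $w(x)=0$, so $\chi u-w$ is a global holomorphic section with the given value at $x$.

Thus the Hilbert space of holomorphic sections of $\mathcal E^*\otimes L^m$, with the $L^2$ norm, maps onto every fiber. A surjection of Hilbert bundles has local holomorphic right inverses, so its kernel is a Hilbert bundle. Dualizing and tensoring with $E=L^m$ gives the sequence. ∎

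**Lemma 3.3.** *For every holonomic complex $M$, the natural map $\operatorname{Sol}M\otimes_{\mathbb C}\mathfrak h\to R\mathcal Hom_{\mathcal D}(M,\mathcal O^{\mathfrak h})$ is an isomorphism.*

*Proof.* A local free resolution represents $(\operatorname{Sol}M)_x$ by a complex $C^\bullet$ whose terms are finite sums of copies of $\mathcal O_x$. These are DFN spaces, that is, strong duals of nuclear Fréchet spaces. The differentials are continuous. The cohomology is finite dimensional, so they have closed range.

The stalk $\mathcal O^{\mathfrak h}_x$ is the space $\mathcal L(\mathfrak h^*,\mathcal O_x)$ of continuous linear maps. The functor $\mathcal L(\mathfrak h^*,\cdot)$ is exact on short exact sequences of DFN spaces. Indeed, a map from a Banach space to a DFN space is nuclear, and bounded sequences lift under surjections of DFN spaces. Hence $\mathcal L(\mathfrak h^*,C^\bullet)$ has cohomology $H^*(C^\bullet)\otimes\mathfrak h$. ∎

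*Proof of Theorem 3.1.* For every $\mathcal O$-module $\mathcal E$, the morphism $\eta$ gives a natural morphism
$$\theta_{\mathcal E}:P\otimes\mathcal E\longrightarrow R\mathcal Hom_{\mathcal O}(\mathcal N,\mathcal E).$$
We claim that $H^*(X,\theta_{\mathcal E})$ is a $d$-isomorphism for every Hilbert bundle $\mathcal E$.

First let $\mathcal E=E\otimes\mathcal O^{\mathfrak h'}$, with $E$ a line bundle. For a vector bundle $G$ of finite rank, Hodge theory gives
$$H^i(X,G\otimes\mathcal O^{\mathfrak h'})=H^i(X,G)\otimes\mathfrak h'.$$
Cohomology on $X$ commutes with direct sums and has finite cohomological dimension. By taking resolutions, the formula therefore extends to every bounded complex $G$ of algebraic quasi-coherent sheaves.

Put $E^i_k=\operatorname{Ext}^i_{\mathcal O}(\mathcal T_k[-c],E)$. These spaces are finite dimensional, so the inverse systems $\{E^i_k\otimes\mathfrak h'\}_k$ satisfy the Mittag-Leffler condition. It follows that $H^i(X,\theta_{\mathcal E})$ is the composite
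$$H^i(X,P\otimes E)\otimes\mathfrak h'\longrightarrow\bigl(\varprojlim_kE^i_k\bigr)\otimes\mathfrak h'\longrightarrow\varprojlim_k\,(E^i_k\otimes\mathfrak h').$$
The first map is a $d$-isomorphism by (2). The second is injective, and it is bijective whenever $\varprojlim E^i_k$ is finite dimensional. That is the case for $i<d$, by Lemma 1.1 and (2). So the claim holds for this $\mathcal E$.

For general $\mathcal E$, both sides of $H^i(X,\theta_{\mathcal E})$ vanish when $i$ is sufficiently negative, uniformly in $\mathcal E$. Suppose, for some $i<d$, that $H^*(X,\theta_{\mathcal E})$ is an $i$-isomorphism for all Hilbert bundles. Apply the four lemma to the long exact sequences arising from Lemma 3.2. It gives surjectivity in degree $i$ and injectivity in degree $i+1$. The claim follows by induction.

Now let $\mathcal E$ be the flat Hilbert bundle attached to $\Lambda$. Then $\theta_{\mathcal E}$ is a morphism of complexes of $\mathcal D$-modules; let $C$ be its cone. The claim for $\Omega_X^p\otimes\mathcal E$ gives $H^i(X,\Omega_X^p\otimes C)=0$ for all $p$ and all $i<d$. Hence the de Rham complex $R\mathcal Hom_{\mathcal D}(\mathcal O,C)$ has no hypercohomology in degrees less than $d$.

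Finally, $R\mathcal Hom_{\mathcal D}(\mathcal O,\theta_{\mathcal E})$ is a morphism
$$R\mathcal Hom_{\mathcal D}(P^*,\mathcal E)\to R\mathcal Hom_{\mathcal D}(\mathcal N,\mathcal E),$$
where $P^*$ is the holonomic dual of $P$. By Lemma 3.3 we may replace $\mathcal E$ here by its submodule $\mathcal O\otimes_{\mathbb C}\Lambda$. The morphism then becomes the map $\mathcal P\otimes\Lambda\to f_*\mathbb C_Y\otimes\Lambda$ induced by $\epsilon$. ∎

*Remark.* In degree zero, Theorem 3.1 implies that the image $G$ of $\pi_1(Y)$ has finite index in $\pi_1(X)$. Take $\mathfrak h=\ell^2(\pi_1(X)/G)$. This has a nonzero $G$-invariant vector, so $\mathcal H^0(\mathcal P)\otimes\Lambda$ has a nonzero section. The sheaf $\mathcal H^0(\mathcal P)=\mathcal Hom_{\mathcal D}(\mathcal O,\mathcal H^0(P))$ has no nonzero local sections with nowhere dense support, because $\mathcal O$ is a simple $\mathcal D$-module. The section is therefore nonzero on $Z_0$.

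Since $\pi_1(Z_0)$ maps onto $\pi_1(X)$, we obtain a nonzero finite dimensional invariant subspace of $\mathfrak h$. For an orthonormal basis $\{e_\nu\}$ of this subspace, $\sum|e_\nu|^2$ is a nonzero, constant, summable function on $\pi_1(X)/G$. Hence this set is finite.

## 4. Ogus' theorem

In this section $U=X$ and $\Phi$ is the identity, so that $\mathcal N=R\Gamma_Y\mathcal O$. For $X=\mathbb P^n$, Ogus [Og] expressed $\operatorname{cd}(X\setminus Y)$ in topological terms. For general $X$, Speiser [Sp] characterized the single inequality $\operatorname{cd}(X\setminus Y)<n-1$ by means of formal functions and divisors. Theorem 0.4 determines the cohomological dimension in all cases with ample normal bundle.

*Proof of Theorem 0.4.* Put $T=X\setminus Y$ and $q=\operatorname{pcd}T$. The cohomology of a perverse sheaf on $T$ is computed by the algebraic de Rham complex of a regular holonomic module. This complex has quasi-coherent terms in degrees $-n,\dots,0$. Hence $q\le\operatorname{cd}T$.

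A general complete intersection $S\subset X$ of dimension $c-1$ is smooth and misses $Y$. The perverse sheaf $\mathbb C_S[c-1]$ shows that $q\ge c-1$. Thus
$$r:=n-1-q\le d .$$

By (1), the natural map $\mathcal N\to\mathcal O$ corresponds to a morphism $\mathcal O\to B$; let $C$ be its cone. By Theorem 1.4, $\mathcal H^i(C)$ is regular holonomic for $i<d$.

Let $M$ be a regular holonomic module, and put $\mathcal G=\operatorname{Sol}M$. The map $\operatorname{Ext}^*_{\mathcal D}(M,\mathcal O)\to\operatorname{Ext}^*_{\mathcal D}(M,B)$ is the restriction map
$$H^*(X,\mathcal G)\to H^*(Y,\mathcal G).$$
Since $\mathcal G[n]$ is perverse, Verdier duality gives $H^i_c(T,\mathcal G)=0$ when $n-i>q$, that is, when $i\le r$. The restriction map is therefore an $r$-isomorphism. Equivalently,
$$\operatorname{Ext}^i_{\mathcal D}(M,C)=0\qquad(i<r).$$

Suppose that the first nonzero cohomology module of $C$ occurred in a degree $i<r$. We could then take $M=\mathcal H^i(C)$ and obtain $\operatorname{Ext}^i_{\mathcal D}(M,C)=\operatorname{End}M\ne0$. So $\mathcal H^i(C)=0$ for all $i<r$.

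It follows that $H^*(X,E)\to H^*(X,B\otimes E)$ is an $r$-isomorphism for every vector bundle $E$. By (2) and Serre duality, for every vector bundle $E'$ the map
$$H^j_Y(X,E')\to H^j(X,E')$$
is bijective for $j>n-r$ and surjective for $j=n-r$. The local cohomology sequence gives $H^j(T,E')=0$ for $j\geq n-r=q+1$.

Every coherent sheaf on $T$ is a quotient of the restriction of a vector bundle on $X$. Descending induction on $j$ now gives $\operatorname{cd}T\le q$. ∎

Ottem [Ot] showed that a local complete intersection is an ample subvariety in his sense if and only if its normal bundle is ample and $\operatorname{cd}(X\setminus Y)=c-1$. Theorem 0.4 and Verdier duality replace the second condition by a topological one.

**Corollary 4.1.** *Let $Y\subset X$ be a connected local complete intersection of dimension $d$ and codimension $c$, with $c,d>0$. Then $Y$ is an ample subvariety if and only if its normal bundle is ample and, for every perverse sheaf $\mathcal G$ on $X$, the map $H^i(X,\mathcal G)\to H^i(Y,\mathcal G)$ is bijective for $i<-c$ and injective for $i=-c$.*

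*Remark.* Theorem 0.4 fails if the normal bundle is only nef. In Serre's example [H2, Ch. VI, §3], $Y$ is an elliptic curve with trivial normal bundle on a ruled surface, and $X\setminus Y$ is Stein but not affine. There $\operatorname{pcd}(X\setminus Y)=0$, while $\operatorname{cd}(X\setminus Y)=1$.
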